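\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\setenumerate[1]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
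\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sheafHom}{\mathcal{H}om}
\newcommand{\sheafEnd}{\mathcal{E}nd}

\title[A sharp Bogomolov inequality]{A sharp Bogomolov inequality for twisted sheaves on hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove a sharp lower bound for the discriminant of a semistable twisted sheaf on a very general polarized hyperk\"ahler variety, and we classify the reflexive sheaves attaining it. The deformation type is arbitrary subject to $b_2\geq 5$, and the period of the twist is a power of any sufficiently large prime. We deduce an inequality and a uniqueness theorem for hyperholomorphic projective bundles on all manifolds of these deformation types.

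The proof uses reduction modulo the prime dividing the period. The Brauer class is wildly ramified there, but its twisted sheaves specialize to untwisted sheaves on a Frobenius cover of the special fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Sheaves twisted by a Brauer class are the pieces into which the derived categories of gerbes and of Brauer--Severi schemes decompose (see Bergh--Schn\"urer~\cite{BS}). Since the work of de~Jong~\cite{dJ} and Lieblich~\cite{Lieblich}, a guiding question has been how small such a sheaf can be. For the rank, this is the period--index problem. For the \emph{normalized discriminant}
\[
\delta(F)=\frac{2rc_2(F)-(r-1)c_1(F)^2}{r^2},\qquad r=\rk F,
\]
it is the first step in deciding which moduli spaces of semistable twisted sheaves are non-empty.

Bogomolov's inequality says that $\delta(F)$ has non-negative degree if $F$ is semistable. It does not see the twist. On a K3 surface there is a sharp refinement, due to Mukai~\cite{Mukai} and, for twisted sheaves, to Yoshioka~\cite{Yoshioka}: a stable sheaf satisfies $\delta(F)\geq 2(1-r^{-2})$, and if equality holds, then it is determined by its Chern character. Both statements come from Riemann--Roch and Serre duality, which control all even $\Ext$-groups on a surface. This control is lost in higher dimensions.

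Our first result is a sharp inequality for hyperk\"ahler varieties of any dimension. In its statement, $q$ is the Beauville--Bogomolov--Fujiki form and $\beta(E)\in\HH^2(X,\bQ/\bZ)$ is the topological class $c_1(E)/\rk E$. The positive rational number $e_X$ is defined in~\eqref{eq-e}; it equals $2$ for a K3 surface.

\begin{mtheorem}[{see Theorem~\ref{t-polarized}}]\label{t-polarized-intro}
Let $(X,h)$ be a very general polarized hyperk\"ahler variety of dimension $2n$ with $b_2(X)\geq5$. Then the following holds for all but finitely many primes $p$. Let $\alpha\in\Br(X)$ have period $m=p^s>1$. Every semistable $\alpha$-twisted sheaf $F$ has rank divisible by $m^n$ and satisfies
\begin{equation}\label{eq-main}
\int_X\delta(F)\,h^{2n-2}\ \geq\ \frac1{12}\Bigl(1-\frac1{m^2}\Bigr)\int_Xc_2(X)\,h^{2n-2}.
\end{equation}
If $F$ is reflexive and equality holds, then $F\cong E^{\oplus l}$ for a stable twisted vector bundle $E$ of rank $m^n$ with $\Ext^*(E,E)=\HH^*(X,\cO_X)$. Up to tensoring with line bundles, these extremal bundles $E$ correspond bijectively, via $E\mapsto\beta(E)$, to the classes $b/m$ which lift $\alpha$ and satisfy
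\[
q(b)\equiv-e_X\pmod m,\qquad b\in\HH^2(X,\bZ)/m.
\]
\end{mtheorem}

Nothing is assumed here about the Chern classes of $F$ or about the way $F$ deforms. If we do assume that $\delta(F)$ remains a Hodge class on all deformations of $X$, then we may drop the assumptions that $X$ is very general and projective.

\begin{mtheorem}[{see Theorem~\ref{t-kahler}}]\label{t-kahler-intro}
Let $X$ be a compact hyperk\"ahler manifold of dimension $2n$ with $b_2(X)\geq5$, and let $\kappa$ be a generic K\"ahler class. Let $m>1$ be a power of a prime outside a finite set depending only on the deformation type. Let $\bP(E)$ be a $\kappa$-stable projective bundle such that $\delta(E)$ remains a Hodge class on all deformations of $X$ and such that $\beta(E)=b/m$ has order $m$.

Then $E$ satisfies \eqref{eq-main} with $\kappa$ in place of $h$. For a given class $b$, there is exactly one such projective bundle attaining equality if $q(b)\equiv-e_X\pmod m$, and there is none otherwise.
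\end{mtheorem}

The closest earlier results are due to O'Grady. He proved existence and uniqueness of rigid stable bundles of rank $r_0^n$ on general polarized varieties of type $K3^{[n]}$ \cite{OG22,OG24}, and of rank~$4$ on fourfolds of Kummer type \cite{OG25}. Markman constructed twisted deformations of the former \cite{Markman24}. These arguments start from explicit models of the deformation type, and they also cover ranks divisible by small primes. For the problems left open, in particular for the types OG6 and OG10, see \cite[Section~4.1]{OGsurvey}. The divisibility of the rank in Theorem~\ref{t-polarized-intro} agrees with the lower bounds on the index which Bottini--Huybrechts~\cite{BH} obtain by Hodge theory.

Our theorems have two limitations. We do not determine the excluded primes, and we do not treat periods with several prime factors.

Both theorems are deduced from the following statement in mixed characteristic.

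\begin{mtheorem}[{see Theorem~\ref{t-order}}]\label{t-order-intro}
Let $\cX$ be a smooth projective scheme over $W(\overline{\bF}_p)$, with $p$ odd, whose special fiber $Y$ is ordinary. Let $\alpha$ be a $p^s$-torsion Brauer class on the geometric generic fiber whose associated $2$-form on $Y$ is symplectic (see Definition~\ref{def-symplectic}). After a finite extension of the base, $\alpha$ is the class of $\Lambda\otimes\Gamma$, where $\Gamma$ is an Azumaya algebra on $\cX$ and $\Lambda$ is a locally free algebra on $\cX$ whose restriction to $Y$ is the commutative algebra $\cO_Y^{1/p^s}$.
\end{mtheorem}

Thus twisted sheaves specialize to sheaves on the source of a power of Frobenius. The right hand side of \eqref{eq-main} is the Riemann--Roch correction for this morphism, and the difference of the two sides is governed by the usual Bogomolov inequality in characteristic~$p$.

The algebra $\Lambda$ is an analog, at a root of unity, of the Frobenius-constant quantizations of Bezrukavnikov--Kaledin~\cite{BezKal}, and it is glued by a similar obstruction calculus. The relation between wild Brauer classes and $2$-forms is due to Bloch--Kato~\cite{BK}. The idea of moving projective bundles along twistor lines in order to study Brauer classes goes back to Huybrechts--Schr\"oer~\cite{HS}; see also~\cite{HMSYZ}.

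\subsection*{Outline}
In Section~\ref{sec-darboux}, we prove a Darboux theorem for wild Brauer classes. It provides local orders, which we glue in Section~\ref{sec-orders} to obtain Theorem~\ref{t-order-intro}. Section~\ref{sec-reduction} describes the specialization of semistable twisted sheaves. In Section~\ref{sec-hk}, we verify the hypotheses for hyperk\"ahler varieties and prove Theorems~\ref{t-polarized-intro} and~\ref{t-kahler-intro}.

\subsection*{Notation and conventions}
For gerbes and twisted sheaves, we refer to \cite[Sections~3 and~4]{BS}. We write Brauer groups additively. Stability always means slope stability, and semistable sheaves are torsion-free. For a twisted coherent sheaf $F$ of rank $r>0$, the precise definition of the normalized discriminant is $\delta(F)=-\ch_2(\mathrm{R}\sheafHom(F,F))/r^2$. It is additive on derived tensor products. Every holomorphic projective bundle has the form $\bP(E)$ for a twisted vector bundle $E$. Its obstruction class in $\HH^2(X,\mu_r)$ defines $\beta(E)\in\HH^2(X,\bQ/\bZ)$. Signs are chosen such that $\beta(E)$ lifts the Brauer class and equals $c_1(E)/r$ if $E$ is topologically a vector bundle.

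A \emph{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$ such that $\HH^0(X,\Omega^2)$ is spanned by a symplectic form. If $\dim X=2n$, there are positive rational numbers $a,a'$ with $\int x^{2n}=a\,q(x)^n$ and $\int c_2(X)x^{2n-2}=a'q(x)^{n-1}$ for all $x\in\HH^2(X,\bC)$ (see \cite[Section~1]{Huybrechts}). We put
\begin{equation}\label{eq-e}
e_X=\frac{(2n-1)\,a'}{12\,a}.
\end{equation}

Throughout Sections~\ref{sec-darboux}--\ref{sec-reduction}, we fix an odd prime $p$ and a power $m=p^s>1$. We let $k=\overline{\bF}_p$ and $W=W(k)$. We let $\overline K$ be an algebraic closure of $W[1/p]$, with valuation ring $(\overline W,\fm)$, and we fix a primitive $m$-th root of unity $\zeta\in\overline W$. Finally, $\cX$ is a smooth projective $W$-scheme with connected fibers of dimension $2n$, with geometric generic fiber $X$ and special fiber $Y$. We assume that $Y$ is \emph{ordinary}, i.e., that $\HH^i(Y,d\Omega^j_Y)=0$ for all $i$ and~$j$.

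\section{A Darboux theorem for Brauer classes}\label{sec-darboux}

In this section, we show that a sufficiently ramified Brauer class is a sum of $n$ symbols, locally around each point of $Y$.

Let $\cM^j_s$ denote the $j$-th sheaf of nearby cycles of $\mu_m^{\otimes j}$ on $Y_{\text{\'et}}$. Its stalk at a closed point $y$ is $\HH^j(R[1/p],\mu_m^{\otimes j})$, where $R$ is the henselization of $\cX_{\overline W}$ at $y$. Note that $R[1/p]^\times=\overline K^\times R^\times$, and that symbols with an entry in $\overline K^\times$ vanish since this group is divisible.

\begin{theorem}[{\cite[Theorem~1.4, Proposition~7.3, Theorem~8.1]{BK}}]\label{t-BK}
\rule{0mm}{1mm}
\begin{enumerate}
\item The stalks of $\cM^j_s$ are generated by symbols of units of $R$. Logarithmic differentiation defines a surjection $\cM^j_s\to W_s\Omega^j_{Y,\log}$. Its kernel is generated by the symbols with first entry in $1+\fm R$.
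\item This surjection induces isomorphisms on all cohomology groups, and we have $\dim_{\bF_p}\HH^i(Y,\Omega^j_{Y,\log})=\dim_k\HH^i(Y,\Omega^j_Y)$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def-symplectic}
Since $R[1/p]$ has trivial Picard group, $\zeta$ identifies the stalk of $\cM^2_s$ with $\Br(R[1/p])[m]$. Hence $\alpha\in\Br(X)[m]$ defines a section $\xi(\alpha)$ of $\cM^2_s$. We denote its image in $\HH^0(Y,\Omega^2_{Y,\log})$ by $\omega(\alpha)$. We call $\alpha$ \emph{symplectic} if $\omega(\alpha)$ is everywhere non-degenerate.
\end{definition}

Given $2n$-tuples $x$ and $f$ of units in a ring, put $S(x)=\sum_{i=1}^n\{x_i,x_{n+i}\}$. Define $x*f$ by $(x*f)_i=x_if_{n+i}^{-1}$ and $(x*f)_{n+i}=x_{n+i}f_i$ for $1\leq i\leq n$. Then
\begin{equation}\label{eq-substitution}
S(x*f)=S(x)+\sum_{i=1}^{2n}\{x_i,f_i\}+S(f).
\end{equation}
The same formula holds for the $2$-forms $\dlog S(x)=\sum_i\dlog x_i\wedge\dlog x_{n+i}$.

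\begin{lemma}\label{l-darboux}
Let $A$ be the henselization of $Y$ at a closed point, and let $\omega\in\Omega^2_{A,\log}$ be non-degenerate.
\begin{enumerate}
\item\label{it-darboux} There is a tuple $x$ of units of $A$ with $\omega=\dlog S(x)$. In particular, the forms $\dlog x_i$ are a basis of $\Omega^1_A$.
\item\label{it-span} For any such $x$, each $\eta\in\Omega^2_{A,\log}$ has the form $\sum_i\dlog x_i\wedge\dlog f_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_1,\ldots,t_{2n}$ be parameters. Write each unknown as $\sum_eu_e^pt^e$, with $0\leq e_i<p$. The equations then become polynomial equations in the $u_e$. By Artin approximation, it is enough to solve them in $k[[t_1,\ldots,t_{2n}]]$.

Give $t_i$ and $dt_i$ weight one. A logarithmic form is closed and fixed by the Cartier operator, which divides weights by $p$. Hence the component of lowest weight $w\geq2$ of a non-zero logarithmic $2$-form is killed by the Cartier operator. It is therefore exact, so it equals $\sum_idt_i\wedge da_i$ for homogeneous polynomials $a_i$ of degree $w-1$.

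For \ref{it-span}, we may assume that $x_i=1+t_i$. Subtracting $\sum_i\dlog x_i\wedge\dlog(1+a_i)$ from $\eta$ raises the lowest weight, and the process converges.

For \ref{it-darboux}, choose the parameters such that $\omega$ agrees with $\sum dt_i\wedge dt_{n+i}$ at the origin, and start with $x_i=1+t_i$. Then $\omega-\dlog S(x)$ has lowest weight $w\geq3$. Put $f_i=1+a_i$. As $\dlog S(f)$ has weight at least $2w-2>w$, formula \eqref{eq-substitution} shows that replacing $x$ by $x*f$ raises the lowest weight. Again the process converges.
\end{proof}

\begin{proposition}\label{p-darboux}
Let $\alpha\in\Br(X)[m]$ be symplectic, and let $R$ be the henselization of $\cX_{\overline W}$ at a closed point of $Y$. Then the germ $\xi$ of $\xi(\alpha)$ equals $S(x)$ for a tuple $x$ of units of $R$.
\end{proposition}

\begin{proof}
Let $H$ denote the stalk of $\cM^2_s$. For $0\neq c\in\fm$, let $D_c\subset H$ be generated by the symbols $\{1+ca,b\}$ with $a\in R$ and $b\in R^\times$. Let $D$ be the union of the groups $D_c$.

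\textbf{Step 1: Solving modulo $D$.} Since $\cM^2_s\to\cM^2_{s-1}$ is surjective, the kernel of $\cM^2_s\to\cM^2_1$ is $p\cM^2_s$. Theorem~\ref{t-BK} now gives $H/(D+pH)=\Omega^2_{A,\log}$, where $A=R/\fm R$. By Lemma~\ref{l-darboux}.\ref{it-darboux}, we find $x$ with $\xi\equiv S(x)$ modulo $D+pH$. Assume that $\xi\equiv S(x)+p^j\eta$ modulo $D$, with $j\geq1$. By Lemma~\ref{l-darboux}.\ref{it-span}, we may write $\eta\equiv\sum\{x_i,f_i\}$ modulo $D+pH$. Then $\xi\equiv S(x*f^{p^j})$ modulo $D+p^{j+1}H$ by \eqref{eq-substitution}. Since $mH=0$, we arrive at $\xi-S(x)\in D_c$ for some $c$.

\textbf{Step 2: The group $D_c/D_{c^2}$.} The rule $a\otimes b\mapsto\{1+ca,b\}$ defines a surjection $R\otimes_\bZ R^\times\to D_c/D_{c^2}$. It kills $b\otimes b$, since $\{1+cb,b\}=\{1+cb,-cb\}=0$. It also kills $R\otimes\overline W^\times$. By the presentation of K\"ahler differentials in \cite[Lemma~4.2]{BK}, it factors through $\Omega^1_{R/\overline W}$ via $a\otimes b\mapsto a\dlog b$. This module is free on the forms $\dlog x_i$. Hence each element of $D_c$ is congruent modulo $D_{c^2}$ to a sum $\sum\{x_i,f_i\}$ with $f_i\in1+cR$.

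We also have $\{1+ca,1+cb\}\in D_{c^2}$ for all $a,b\in R$. By additivity in $a$, it is enough to check this if $a$ is a unit. Put $u=1+ca(1+cb)$. The Steinberg relation gives $\{u,a(1+cb)\}=0$, and $u\equiv1+ca$ modulo $c^2$. Thus, modulo $D_{c^2}$,
\[
\{1+ca,1+cb\}\equiv\{u,1+cb\}=-\{u,a\}\equiv-\{1+ca,a\}=0.
\]

\textbf{Step 3: Iteration.} If $\xi-S(x)\in D_c$, then Step~2 and \eqref{eq-substitution} provide $f\equiv1\pmod c$ with $\xi-S(x*f)\in D_{c^2}$. By Hensel's lemma, $1+cR$ consists of $m$-th powers as soon as $c\in m^2\fm$, and then $D_c=0$. So the iteration stops after finitely many steps.
\end{proof}

\section{Orders with commutative reduction}\label{sec-orders}

In this section, $O$ denotes the valuation ring of a finite extension $K\subset\overline K$ of $W[1/p]$ containing $\zeta$, and $\pi$ denotes a uniformizer. We enlarge $K$ whenever necessary. Let $\varphi\colon Y\to Y$ be the $s$-th power of the absolute Frobenius, and put $\cB=\varphi_*\cO_Y=\cO_Y^{1/m}$. Note that $\cB$ has no non-trivial $\cO_Y$-algebra endomorphisms, even locally.

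\begin{construction}\label{cons-order}
Let $R$ be the ring of an affine \'etale chart of $\cX_O$, or the henselization at a closed point. Let $x$ be a tuple of units such that the forms $\dlog x_i$ are a basis of $\Omega^1_{R/\pi}$. We let $\Lambda(x)$ be the $R$-algebra with generators $X_1,\ldots,X_{2n}$ and relations
\[
X_i^m=x_i\quad(1\leq i\leq2n),\qquad X_iX_{n+i}=\zeta X_{n+i}X_i\quad(1\leq i\leq n),
\]
all other pairs of generators commuting. It is free of rank $m^{2n}$. The algebra $\Lambda(x)[1/p]$ is a tensor product of symbol algebras, with class $S(x)$ for the appropriate sign convention. Since $\zeta\equiv1\pmod\pi$ and the $x_i$ form a $p$-basis of $R/\pi$, we have $\Lambda(x)/\pi=(R/\pi)^{1/m}$.
\end{construction}

The next two lemmas adapt classical arguments of Samuel and of Auslander--Goldman~\cite{AG}.

\begin{lemma}\label{l-lefschetz}
Let $R$ be a regular local ring, and let $\pi$ be a regular parameter. Let $M$ be a reflexive $R$-module and put $N=M/\pi M$. Assume that the double dual $N^{\vee\vee}$ over $R/\pi$ is free, and that $N^{\vee\vee}/N$ is supported in codimension at least $3$ in $\operatorname{Spec}R/\pi$. Then $N=N^{\vee\vee}$.
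\end{lemma}

\begin{proof}
The module $N$ is torsion-free. If the claim fails, we may localize and assume that $N^{\vee\vee}/N$ is non-zero of finite length and that $\dim R/\pi\geq3$. Let $\mathfrak n$ be the maximal ideal. Then $\HH^1_{\mathfrak n}(N)=N^{\vee\vee}/N$ and $\HH^2_{\mathfrak n}(N)=0$. Hence $\pi$ acts surjectively on $\HH^2_{\mathfrak n}(M)$. Since $M$ is reflexive, this module has finite length by local duality, so it vanishes. We also have $\HH^1_{\mathfrak n}(M)=0$. It follows that $\HH^1_{\mathfrak n}(N)=0$, a contradiction.
\end{proof}

\begin{lemma}\label{l-local}
Let $R$ be the henselization of $\cX_O$ at a closed point. Let $\Lambda=\Lambda(x)$ and $\Lambda'=\Lambda(x')$ have the same class in $\Br(R[1/p])$. Then $\Lambda\cong\Lambda'$ as $R$-algebras. Moreover, every $R$-automorphism of $\Lambda$ is inner.
\end{lemma}

\begin{proof}
Put $B=(R/\pi)^{1/m}$, a regular local ring. Choose an invertible bimodule between $\Lambda'[1/p]$ and $\Lambda[1/p]$, and inside it a $\Lambda'$-$\Lambda$-lattice $M$ which is reflexive over $R$. Then $N=M/\pi M$ is a torsion-free right $B$-module of rank one, so $\End_B(N)=B$. The left action gives an $R/\pi$-algebra homomorphism $B=\Lambda'/\pi\to\End_B(N)=B$, which must be the identity. Hence the first map in the exact sequence
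\[
\End_\Lambda(M)\to\End_B(N)\to\Ext^1_\Lambda(M,M)\xrightarrow{\pi}\Ext^1_\Lambda(M,M)
\]
is surjective. As $M[1/p]$ is projective, $\Ext^1_\Lambda(M,M)$ is killed by a power of $\pi$. Therefore it vanishes.

Let $\mathfrak p\ni\pi$ be a prime of $R$ of height at most $3$. The ring $\Lambda_{\mathfrak p}$ is local. The projective dimension of $M_{\mathfrak p}$ over it equals that of $N_{\mathfrak p}$ over $B_{\mathfrak p}$, which is at most one. If it were one, a minimal resolution and Nakayama's lemma would give $\Ext^1_\Lambda(M,M)_{\mathfrak p}\neq0$. Thus $N$ agrees with $N^{\vee\vee}\cong B$ outside codimension $3$, and $N\cong B$ by Lemma~\ref{l-lefschetz}. Consequently $M\cong\Lambda$ as a right module. The left action yields a homomorphism $\Lambda'\to\Lambda$ which is bijective modulo $\pi$, and hence bijective.

Now let $g$ be an automorphism of $\Lambda$. The $R$-module of all $u\in\Lambda$ with $ua=g(a)u$ for all $a$ is reflexive. It has rank one by the Skolem--Noether theorem, so it is free. A generator $u$ is invertible at the height one primes different from $(\pi)$, because $\Lambda$ is Azumaya there. It is invertible at $(\pi)$, because $u\notin\pi\Lambda$ and $B$ is a domain. Hence the determinant of multiplication by $u$ is a unit, and $u\in\Lambda^\times$.
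\end{proof}

\begin{theorem}\label{t-order}
Let $\alpha\in\Br(X)[m]$ be symplectic. For $K$ large enough, there are a locally free algebra $\Lambda$ and an Azumaya algebra $\Gamma$ on $\cX_O$ with the following properties.
\begin{enumerate}
\item We have $\Lambda/\pi\cong\cB$.
\item\label{it-division} The algebra $\Lambda_{\overline K}$ is Azumaya of degree $m^n$. It is a division algebra at the generic point of $X$, and its period is divisible by $m$.
\item\label{it-gamma} We have $\alpha=[\Lambda_{\overline K}]+[\Gamma_{\overline K}]$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{The gerbe of local orders.} Let $\sigma$ be an automorphism of $\overline K$ over $W$ with $\sigma(\zeta)=\zeta^{-1}$. It acts trivially on $Y$, and hence on $\HH^0(Y,\cM^2_s)$ by Theorem~\ref{t-BK}. Therefore $\sigma^*\alpha=-\alpha$ \'etale locally around each point of $Y$. By Proposition~\ref{p-darboux} and quasi-compactness, we may choose $K$ Galois such that $\alpha$ is defined over $K$ and such that $Y$ is covered by \'etale charts of $\cX_O$ on whose generic fibers $\alpha=S(x)=-\sigma^*\alpha$.

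Let $\cO$ denote the restriction of the structure sheaf of $\cX_O$ to $Y_{\text{\'et}}$. Let $\cG$ be the stack of $\cO$-algebras which are locally isomorphic to $\Lambda(x)$ for some $x$ with $S(x)=\alpha$. By Lemma~\ref{l-local}, it is a gerbe, and the automorphism sheaf of an object $\Lambda$ is $\cU=\Lambda^\times/\cO^\times$. For $j\geq1$, let $\cU^j\subset\cU$ be the image of $1+\pi^j\Lambda$. Since $\cB$ is commutative, we have identifications
\[
\cU/\cU^1=\cB^\times/\cO_Y^\times,\qquad\cU^j/\cU^{j+1}=\cB/\cO_Y,
\]
which are independent of the object. Let $\cG_j$ be the rigidification of $\cG$ along $\cU^j$.

\textbf{The first obstruction.} The gerbe $\cG_1$ is abelian, so it has a class $o$ in $\HH^2(Y,\cB^\times/\cO_Y^\times)$. We have $(\sigma^*\Lambda(x))^{\mathrm{op}}=\Lambda(\sigma x)$, and this algebra has class $-\sigma^*\alpha=\alpha$. Hence $\Lambda\mapsto(\sigma^*\Lambda)^{\mathrm{op}}$ is an autoequivalence of $\cG$. It sends conjugation by $u$ to conjugation by $\sigma(u)^{-1}$, so it induces inversion on the band of $\cG_1$. Thus $o=-o$. Since the band is killed by the odd number $m$, we get $o=0$, and $\cG_1$ has a global object.

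\textbf{The higher obstructions.} The lifts of a global object of $\cG_j$ to $\cG_{j+1}$ form a gerbe banded by $\cB/\cO_Y$. This coherent sheaf is an iterated extension of Frobenius push-forwards of $d\cO_Y$, so it is acyclic by ordinarity. We obtain a compatible system of global objects of the gerbes $\cG_j$. As $\cU^j$ acts trivially modulo $\pi^j$, the system defines a locally free algebra on the formal completion of $\cX_O$. By Grothendieck's existence theorem, it comes from a locally free algebra $\Lambda$ on $\cX_O$ with $\Lambda/\pi\cong\cB$.

On a small affine chart, our object of $\cG_1$ is isomorphic to the image of some $\Lambda(x)$. Such an isomorphism lifts successively to all $\cG_j$, since the lifts form torsors under $\cB/\cO_Y$. Hence the $\pi$-adic completions of $\Lambda$ and $\Lambda(x)$ are locally isomorphic. In particular, the locus where $\Lambda$ is not Azumaya is contained in $Y$ in a neighborhood of $Y$. By properness, $\Lambda_K$ is Azumaya.

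\textbf{Proof of \ref{it-division} and \ref{it-gamma}.} The stalk of $\Lambda$ at the generic point of $Y$ is a domain, since its reduction is a field. So $\Lambda_K$ is generically a division algebra. Let $L$ be the completion of the function field of $\cX_O$ along $Y$. Over a finite unramified extension of $L$, the class $(m/p)[\Lambda_K]$ is represented by the algebra of Construction~\ref{cons-order} for $p$ and $\zeta^{m/p}$ in place of $m$ and $\zeta$. This is a division algebra for the same reason. Both arguments remain valid over every finite extension of $K$, which proves \ref{it-division}.

The class $\gamma=\alpha-[\Lambda_K]$ is split by an unramified extension of $L$. It therefore has a residue in $\HH^1(k(Y),\bQ/\bZ)$, which we kill by a sufficiently ramified extension of $K$. Then $\gamma$ extends over the generic point of $Y$. It extends to $\cX_O$ by purity \cite{Ces}, and it is represented there by an Azumaya algebra $\Gamma$ by Gabber's theorem \cite{Gabber}.
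\end{proof}

\section{Specialization of twisted sheaves}\label{sec-reduction}

We keep the notation of Theorem~\ref{t-order} and fix an ample class $h$ on $\cX$. Note that $c_1(Y)=0$, since $Y$ is symplectic. In this section, we make the following additional assumptions.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} The variety $Y$ is simply connected, $\HH^0(Y,\Omega^1_Y)=\HH^1(Y,\cO_Y)=0$, and $\Omega^1_Y$ is semistable. Moreover, $\HH^i(X,\cO_X)$ and $\HH^i(Y,\cO_Y)$ have the same dimension for all $i$.
\item\label{A2} The class of $\Lambda_{\overline K}$ is killed by $m$.
\end{enumerate}
We identify the $\ell$-adic cohomology rings of $X$ and $Y$, for a prime $\ell\neq p$.

\begin{lemma}\label{l-charp}
A semistable sheaf $V$ on $Y$ satisfies $\delta(V)h^{2n-2}\geq0$. If equality holds, then $V^{\vee\vee}\cong L^{\oplus l}$ for a line bundle $L$, and $V^{\vee\vee}/V$ is supported in codimension at least $3$. Every numerically trivial line bundle on $Y$ is trivial.
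\end{lemma}

\begin{proof}
Since $\Omega^1_Y$ is semistable of slope zero, semistable sheaves on $Y$ are strongly semistable \cite[Theorem~2.1]{MR}. The inequality is then \cite[Theorem~3.2]{Langer04}. If equality holds, the inequality for $V^{\vee\vee}$ shows that $V^{\vee\vee}/V$ vanishes in codimension $2$. The reflexive sheaf $G=\sheafEnd(V^{\vee\vee})$ is strongly semistable \cite[Theorem~6.1]{Langer04}, with $c_1(G)=0$ and $\ch_2(G)h^{2n-2}=0$. By \cite[Theorem~4.1]{Langer11}, it is locally free with numerically trivial Chern classes.

Any strongly semistable bundle $G$ with numerically trivial Chern classes is trivial. Indeed, its Frobenius pull-backs form a bounded family \cite[Theorem~4.2]{Langer04} and are defined over one finite field, so two of them are isomorphic. By \cite{LS}, some Frobenius pull-back is trivialized by a finite \'etale cover, and hence is trivial. Since $\HH^0(Y,\Omega^1_Y)=0$, a trivial bundle carries only the trivial connection. So $G$ is trivial by Cartier descent.

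This proves the last claim. It also shows that $\End(V^{\vee\vee})$ is a full matrix algebra of size $\rk V$, which gives the decomposition of $V^{\vee\vee}$.
\end{proof}

Put $\Sigma=\Lambda\otimes\Gamma$, and write $\Sigma_{\overline K}=\sheafEnd(T)$ for an $\alpha$-twisted vector bundle $T$. The functor $\sheafHom(T,-)$ identifies $\alpha$-twisted sheaves with right $\Sigma_{\overline K}$-modules. By \ref{A2}, we may assume that $m[\Gamma]=0$. Since $\varphi^*$ acts on $\Br(Y)$ as multiplication by $m$, we have $\varphi^*(\Gamma|_Y)\cong\sheafEnd(P)$ for a vector bundle $P$ on $Y$. Hence
\[
\Sigma/\pi\cong\varphi_*\sheafEnd(P),
\]
and $V\mapsto\varphi_*(P^\vee\otimes V)$ identifies coherent sheaves on $Y$ with coherent right modules over $\Sigma/\pi$. Both equivalences preserve semistability, where for modules we only test submodules.

\begin{theorem}\label{t-specialization}
Let $F$ be a semistable $\alpha$-twisted sheaf on $X$. For $K$ large enough, $\sheafHom(T,F)$ extends to an $O$-flat coherent $\Sigma$-module $M$ with $M/\pi M\cong\varphi_*(P^\vee\otimes V)$ for a semistable sheaf $V$ on $Y$. We have
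\begin{equation}\label{eq-specialization}
\rk F=m^n\rk V,\qquad\delta(F)=\frac{\delta(V)}{m^2}+\Bigl(1-\frac1{m^2}\Bigr)\frac{c_2(X)}{12}.
\end{equation}
\end{theorem}

\begin{proof}
Start with any extension $M$ whose reduction is torsion-free. If $M/\pi M$ is not semistable, replace $M$ by the preimage of its maximal destabilizing submodule. This process terminates by Langton's argument \cite[Theorem~2.B.1]{HL}. That argument applies to $\Sigma$-modules without change: an infinite sequence of modifications produces compatible flat quotient modules modulo all powers of $\pi$, and hence a destabilizing quotient module on the generic fiber.

The rank of $M$ equals both $m^n\rk P\rk F$ and $m^{2n}\rk P\rk V$, which gives the first formula. The map $\varphi_*$ multiplies cycle classes of codimension $i$ by $m^{2n-i}$, and $\td(Y)=1+c_2(Y)/12+\cdots$. For any sheaf $G$ of positive rank on $Y$, Grothendieck--Riemann--Roch therefore gives
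\begin{equation}\label{eq-GRR}
\delta(\varphi_*G)=m^{-2}\delta(G)+(1-m^{-2})\,c_2(Y)/6.
\end{equation}
Applying this to the reductions of $M$ and of $\Sigma$, we get
\begin{align*}
\delta(T)+\delta(F)&=m^{-2}(\delta(P)+\delta(V))+(1-m^{-2})\,c_2(X)/6,\\
2\delta(T)&=2m^{-2}\delta(P)+(1-m^{-2})\,c_2(X)/6.
\end{align*}
The second formula follows.
\end{proof}

\begin{corollary}\label{c-extremal}
Every semistable $\alpha$-twisted sheaf $F$ on $X$ satisfies \eqref{eq-main}. If $F$ is reflexive and equality holds, then $F\cong E^{\oplus l}$ for a stable twisted vector bundle $E$ with
\begin{equation}\label{eq-extremal}
\rk E=m^n,\qquad\delta(E)=(1-m^{-2})\,c_2(X)/12
\end{equation}
and $\Ext^*(E,E)=\HH^*(X,\cO_X)$. Two such bundles $E$ and $E'$ are isomorphic if $c_1(\sheafHom(E,E'))=0$.
\end{corollary}

\begin{proof}
The inequality follows from \eqref{eq-specialization} and Lemma~\ref{l-charp}. Assume that $F$ is reflexive and that equality holds. Then $M$ is reflexive, since its generic fiber is reflexive and its reduction is torsion-free. Lemma~\ref{l-charp} and Lemma~\ref{l-lefschetz} show that $V\cong L^{\oplus l}$. In particular, $M$ is locally projective over $\Sigma$, and $\sheafEnd_\Sigma(M)$ is a vector bundle with reduction $\varphi_*\sheafEnd(V)$.

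Since $\HH^1(Y,\cO_Y)=0$, the finite $O$-algebra $\End_\Sigma(M)$ reduces to the matrix algebra $\End(V)$. Lifting matrix units gives $M\cong M_1^{\oplus l}$, where the reduction of $M_1$ corresponds to $L$. Let $E$ be the twisted bundle defined by $M_1$. It satisfies \eqref{eq-extremal} by \eqref{eq-specialization}. It is stable because all semistable twisted sheaves have rank divisible by $m^n$. Semicontinuity gives $\dim\Ext^i(E,E)\leq\dim\HH^i(Y,\cO_Y)$. Since $\cO_X$ is a direct summand of $\sheafEnd(E)$, we get $\Ext^*(E,E)=\HH^*(X,\cO_X)$.

Let $E'$, $M_1'$ and $L'$ be a second such triple. The bundle $\sheafHom_\Sigma(M_1,M_1')$ has generic fiber $\sheafHom(E,E')$ and special fiber $\varphi_*(L^{-1}\otimes L')$. If its first Chern class vanishes, then $L^{-1}\otimes L'$ is numerically trivial, and hence trivial. An isomorphism $L\cong L'$ lifts to an isomorphism $M_1\cong M_1'$, again because $\HH^1(Y,\cO_Y)=0$.
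\end{proof}

\section{Twisted sheaves on hyperk\"ahler manifolds}\label{sec-hk}

We now work over $\bC$ and fix a polarized deformation class of hyperk\"ahler varieties of dimension $2n$ with $b_2\geq5$. Every hyperk\"ahler manifold deforms to a projective one \cite{Huybrechts}, so all deformation types with $b_2\geq5$ occur.

An open subscheme of a Hilbert scheme provides a polarized family $f\colon(\mathfrak X,h)\to S$ in this class with submersive period map. Here $S$ is smooth and geometrically connected over a number field $k_0\subset\bC$. We call $(X,h)$ \emph{very general} if it is the fiber at a complex point lying over the generic point of $S$. Such a variety has Picard number one.

\subsection{Ordinary reduction}

The next proof follows the argument with the Gauss--Manin connection which is familiar from Ogus's work on K3 surfaces \cite{Ogus}.

\begin{proposition}\label{p-ordinary}
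For all but finitely many primes $p$, there is a smooth projective $W$-scheme $\cX$ whose special fiber is ordinary and satisfies \ref{A1}, and whose generic fiber is a base change of the generic fiber of $f$.
\end{proposition}

\begin{proof}
Let $H^*$ be the de Rham cohomology algebra of a fiber. For $x\in H^2$, let $W^\bullet(x)$ be the monodromy filtration of multiplication by $x$. This is the unique finite decreasing filtration of $H^*$ such that $xW^i\subset W^{i+2}$ and $x^j\colon\operatorname{gr}^{n-j}\to\operatorname{gr}^{n+j}$ is bijective for all $j\geq0$. On complex fibers, the form
\[
q_h(x,y)=(2n-1)(h^{2n})(xyh^{2n-2})-(2n-2)(xh^{2n-1})(yh^{2n-1})
\]
is a non-zero multiple of $q$.

Spread out $f$ over a localization of the ring of integers of $k_0$. After shrinking the base, which we still denote by $S$, we may assume that it is smooth over $\bZ$ and that the following conditions hold.
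\begin{enumerate}
\item The Hodge and de Rham cohomology sheaves are free and commute with base change, the Hodge spectral sequence degenerates, and the cotangent bundles of the fibers are semistable.
\item\label{it-HL} A generator $u$ of $f_*\Omega^2$ is symplectic on each fiber. A generator $\bar u$ of $\mathrm R^2f_*\cO$ induces isomorphisms $\bar u^j\colon\HH^{n-j}(\Omega^i)\to\HH^{n+j}(\Omega^i)$ on each fiber.
\item\label{it-Fujiki} The form $q_h$ is perfect, and $x^{2n}$ and $xh^{2n-1}$ are unit multiples of $q_h(x,x)^n$ and $q_h(x,h)$, respectively.
\item\label{it-KS} The class $h$ and the derivatives of $u$ of order at most $2$ generate the relative de Rham cohomology in degree $2$.
\item\label{it-opposite} On each geometric fiber, any two isotropic classes $x,y\in H^2$ with $q_h(x,y)\neq0$ satisfy $H^l=(W^i(x)\cap H^l)\oplus(W^{l-i+1}(y)\cap H^l)$ for all $i$ and $l$.
\end{enumerate}
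Indeed, these conditions are constructible and hold in characteristic zero. For \ref{it-KS}, this is because the period map is submersive. For \ref{it-opposite}, it is the Hodge decomposition if $(x,y)=(u,\bar u)$. The general case follows because $\operatorname{Spin}(H^2)$ acts on $H^*$ by graded algebra automorphisms \cite[Section~4]{LL}, transitively on pairs of non-orthogonal isotropic lines.

Consider a fiber $Y$ over a $k$-point of $S$. Its conjugate spectral sequence degenerates for dimension reasons. Let $G^\bullet$ be the resulting multiplicative filtration, with $\operatorname{gr}^j_GH^l=\HH^j(Y,\mathcal H^{l-j}(\Omega^\bullet_Y))$. Let $v\in G^2H^2$ be the image of $\bar u$ under the $p$-th power map $\cO\to\Omega^\bullet$. By \ref{it-HL} and the Cartier isomorphism, $G^\bullet=W^\bullet(v)$, and the Hodge filtration is $W^\bullet(u)$. We have $u^{n+1}=v^{n+1}=0$. Since $h\in G^1$, we also have $vh^{2n-1}=0$. By \ref{it-Fujiki}, the classes $u$ and $v$ are isotropic and $q_h(v,h)=0$.

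As $Y$ varies in a component of $S_k$, the class $v$ is a nowhere vanishing horizontal section. If $q_h(u,v)$ vanished identically, then $v$ would be orthogonal to all derivatives of $u$, contradicting \ref{it-KS}. So we may choose $Y$ with $q_h(u,v)\neq0$. By \ref{it-opposite}, the Hodge and conjugate filtrations of $Y$ are then opposite. Let $C^i\subset\Omega^\bullet_Y$ be the subcomplex $\cO\to\cdots\to\Omega^{i-1}\to d\Omega^{i-1}$. In the exact sequence
\[
0\to d\Omega^{i-1}_Y[-i]\to\Omega^{\geq i}_Y\oplus C^i\to\Omega^\bullet_Y\to0,
\]
the last map thus induces an isomorphism on hypercohomology. Hence $Y$ is ordinary. It is simply connected by specialization of fundamental groups, so \ref{A1} holds.

Finally, since $W$ has infinite transcendence degree over $\bZ$, the chosen $k$-point lifts to a $W$-point whose \'etale coordinates are algebraically independent.
\end{proof}

\begin{proposition}\label{p-position}
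Let $(X,h)$ be very general. For all but finitely many primes $p$, and for each $\alpha\in\Br(X)$ of period $m=p^s>1$, there is an isomorphism $\overline K\cong\bC$ under which $X$ becomes the geometric generic fiber of the scheme $\cX$ of Proposition~\ref{p-ordinary} and $\alpha$ becomes symplectic.
\end{proposition}

\begin{proof}
The fields $\overline K$ and $\bC$ are isomorphic over the function field of $S$. Fix one such isomorphism. Exclude the primes dividing $q(h)$ or the order of the torsion of $\HH^3(X,\bZ)$. Then $\alpha$ is the image of $b/m$ for some $b\in\HH^2(X,\bZ)$ which is not a multiple of $h$ modulo $p$.

Consider the spectral sequence $\HH^i(Y,\cM^j_1)\Rightarrow\HH^{i+j}(X,\bF_p)$, where we have trivialized the Tate twists. By Theorem~\ref{t-BK}, its terms of total degree $2$ have total dimension $b_2(X)$. Hence the edge map
\[
\rho\colon\HH^2(X,\bF_p)\to\HH^0(Y,\Omega^2_{Y,\log})\cong\bF_p
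\]
is surjective. It kills $h$, and it sends $b$ to $\omega(\alpha)$.

Since the period map is dominant, the monodromy group of $f$ has finite index in the orthogonal group of the lattice $h^\perp$ (see \cite[Section~3]{Andre}). In particular, it acts absolutely irreducibly, so its $\bZ$-span has finite index in $\End(h^\perp)$. For almost all $p$, it therefore acts irreducibly on $h^\perp/p$. Thus $\rho(gb)\neq0$ for some monodromy operator $g$. The action of $g$ on $\HH^2(X,\bZ/m)$ is induced by an automorphism of $\bC$ which fixes the function field of $S$ and all roots of unity. Changing our isomorphism by this automorphism, we achieve $\omega(\alpha)\neq0$. Every non-zero $2$-form on $Y$ is symplectic.
\end{proof}

\subsection{Twistor deformations}

\begin{definition}
A projective bundle $\bP(E)$ on a hyperk\"ahler manifold $X$ is \emph{invariant} if $\delta(E)$ remains of type $(2,2)$ on all deformations of $X$. A K\"ahler class is \emph{generic} if it is not orthogonal to any non-zero integral class of type $(1,1)$.
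\end{definition}

\begin{theorem}[Verbitsky, Markman]\label{t-transport}
Let $g\colon\HH^2(X,\bZ)\to\HH^2(X',\bZ)$ be a parallel transport operator between hyperk\"ahler manifolds, and let $\kappa$ and $\kappa'$ be generic K\"ahler classes. Deformation along a chain of twistor lines inducing $g$ gives a bijection between the isomorphism classes of invariant $\kappa$-stable projective bundles on $X$ and those of invariant $\kappa'$-stable projective bundles on $X'$. It preserves the dimensions of the groups $\Ext^i(E,E)$.
\end{theorem}

\begin{proof}
See \cite[Theorem~2.5, Corollary~8.1]{Verbitsky}, and \cite[Section~6]{Markman20} and \cite[Section~3]{Markman24} for twisted sheaves and twistor paths. The Hermite--Einstein connection of an invariant stable bundle is holomorphic for every complex structure on the twistor line, and its uniqueness gives the bijection along one line. The chain starts and ends with the lines of $\kappa$ and $\kappa'$. It is chosen such that consecutive lines meet at manifolds of Picard number zero, where stability does not depend on the K\"ahler class.
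\end{proof}

From now on, we assume that $p>2n$, that $\HH^3(X,\bZ)$ has no $p$-torsion, and that $a$, $e_X$ and the discriminant of $q$ are $p$-adic units.

\begin{lemma}\label{l-congruence}
Let $E$ be a twisted vector bundle which satisfies \eqref{eq-extremal} and is stable for a generic K\"ahler class. Assume that the order of $\beta(E)$ is divisible by $m$. Then $\beta(E)=b/m$ with $q(b)\equiv-e_X\pmod m$.
\end{lemma}

\begin{proof}
The order of $\beta(E)$ divides $\rk E$, so it equals $p^t$ with $t\geq s$. As $\HH^3(X,\bZ)$ has no $p$-torsion, $E$ is topologically a vector bundle. Write $B=c_1(E)/m^n=b/p^t$, where $b$ is not divisible by $p$. The components $z_i\in\HH^{2i}(X,\bQ)$ of $z=\ch(E)\exp(-B)\td(X)$ are characteristic classes of $\bP(E)$ and $X$. By Theorem~\ref{t-transport}, they remain Hodge classes along all the deformations considered there. Hence the polynomial $\int z_ix^{2n-i}$ vanishes to order at least $(2n-i)/2$ along the quadric $q(x)=0$. It is therefore zero for odd $i$, and a multiple of a power of $q(x)$ for even $i$.

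It follows that $\int z\exp(x)=Q(q(x))$ for a polynomial $Q$. We have $z_0=m^n$ and, by \eqref{eq-extremal}, $z_2=m^n(1+m^{-2})c_2(X)/24$. So
\[
Q(w)=\frac{m^na}{(2n)!}\Bigl(w^n+ne_X(1+m^{-2})\,w^{n-1}+\cdots\Bigr).
\]
By the index theorem, $Q(q(B+\lambda))$ is an integer for each $\lambda\in\HH^2(X,\bZ)$. We have $q(B+\lambda)=q(B)+p^{-t}y$, where $y=2q(b,\lambda)+p^tq(\lambda)$ attains all residues modulo $p$. Since $n<p$, Lagrange interpolation shows that $Q(q(B)+p^{-t}y)$ has $p$-integral coefficients as a polynomial in $y$. The coefficient of $y^n$ gives $t\leq s$, so $t=s$. The coefficient of $y^{n-1}$ then shows that
\[
m\Bigl(\frac{q(b)}{m^2}+e_X\bigl(1+m^{-2}\bigr)\Bigr)
\]
is $p$-integral. This is the desired congruence.
\end{proof}

\begin{lemma}\label{l-monodromy}
For all but finitely many primes $p$, the monodromy group of $X$ acts irreducibly on $\HH^2(X,\bZ)/p$, and transitively on the classes $b\in\HH^2(X,\bZ)/m$ with $q(b)\equiv-e_X$.
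\end{lemma}

\begin{proof}
The monodromy group has finite index in the orthogonal group of $\HH^2(X,\bZ)$ \cite[Theorem~1.1]{BL}. By strong approximation for the spin group, its $p$-adic closure contains the image of $\operatorname{Spin}(\bZ_p)$ for almost all $p$. This image acts irreducibly modulo $p$. By Witt's theorem, it acts transitively on the vectors of a given unit norm, because the orthogonal complement of such a vector has isometries of every determinant and unit spinor norm. Each class in the statement lifts to a vector of norm $-e_X$ by Hensel's lemma.
\end{proof}

\subsection{The inequality and the extremal bundles}

\begin{theorem}\label{t-polarized}
Let $(X,h)$ be very general. For all but finitely many primes $p$, and for each $\alpha\in\Br(X)$ of period $m=p^s>1$, the following statements hold.
\begin{enumerate}
\item\label{it-ineq} Every semistable $\alpha$-twisted sheaf $F$ has rank divisible by $m^n$ and satisfies~\eqref{eq-main}.
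\item\label{it-eq} If $F$ is reflexive and equality holds, then $F\cong E^{\oplus l}$ for a stable twisted vector bundle $E$ satisfying \eqref{eq-extremal} and $\Ext^*(E,E)=\HH^*(X,\cO_X)$.
\item\label{it-class} The map $\beta$ is a bijection from the stable $\alpha$-twisted vector bundles satisfying \eqref{eq-extremal}, up to tensoring with line bundles, to the lifts $b/m$ of $\alpha$ with $q(b)\equiv-e_X\pmod m$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\cX$ as in Proposition~\ref{p-position}, and let $\Lambda$ be as in Theorem~\ref{t-order}. Write $\Lambda_\bC=\sheafEnd(E_0)$ for a twisted vector bundle $E_0$. It satisfies \eqref{eq-extremal}, by \eqref{eq-GRR} applied to $G=\cO_Y$. Since $\Lambda_\bC$ is generically a division algebra, $E_0$ has no non-zero subsheaves of smaller rank. Hence it is stable for every K\"ahler class. The order of $\beta(E_0)$ is divisible by $m$ by Theorem~\ref{t-order}.\ref{it-division}. So Lemma~\ref{l-congruence} gives $\beta(E_0)=b_0/m$ with $q(b_0)\equiv-e_X$. In particular, \ref{A2} holds. Statements \ref{it-ineq} and \ref{it-eq} now follow from Theorem~\ref{t-specialization} and Corollary~\ref{c-extremal}.

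We prove \ref{it-class}. Since $X$ has Picard number one, all K\"ahler classes are generic and define the same notion of stability. The map $\beta$ takes values in the stated set by Lemma~\ref{l-congruence}. If $\beta(E)=\beta(E')$, then $c_1(\sheafHom(E,E'))/m^{2n}$ is an integral class of type $(1,1)$. After tensoring $E'$ with a line bundle, it vanishes, and then $E\cong E'$ by Corollary~\ref{c-extremal}.

Conversely, let $b/m$ be a lift of $\alpha$ with $q(b)\equiv-e_X$. By Lemma~\ref{l-monodromy}, there is a monodromy operator sending $b_0$ to $b$ modulo $m$. Theorem~\ref{t-transport} transports $\bP(E_0)$ to a stable projective bundle $\bP(E)$ on $X$ which satisfies \eqref{eq-extremal} and has $\beta(E)=b/m$. Its Brauer class is $\alpha$.
\end{proof}

\begin{theorem}\label{t-kahler}
Fix a deformation type of hyperk\"ahler manifolds of dimension $2n$ with $b_2\geq5$. For all but finitely many primes $p$, the following holds for each $m=p^s>1$, each manifold $X$ of this type, and each generic K\"ahler class $\kappa$ on $X$.

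Let $b\in\HH^2(X,\bZ)$ be not divisible by $p$. Every invariant $\kappa$-stable projective bundle $\bP(E)$ with $\beta(E)=b/m$ satisfies
\[
\int_X\delta(E)\,\kappa^{2n-2}\ \geq\ \frac1{12}\Bigl(1-\frac1{m^2}\Bigr)\int_Xc_2(X)\,\kappa^{2n-2}.
\]
Equality is attained if and only if $q(b)\equiv-e_X\pmod m$. In that case it is attained by a unique projective bundle, which satisfies \eqref{eq-extremal} and $\Ext^*(E,E)=\HH^*(X,\cO_X)$.
\end{theorem}

\begin{proof}
Fix one very general polarized variety $(X',h)$ of the given deformation type, and exclude the primes excluded for it in Theorem~\ref{t-polarized}. By Lemma~\ref{l-monodromy}, there is a parallel transport operator $g\colon\HH^2(X,\bZ)\to\HH^2(X',\bZ)$ such that $gb$ is not a multiple of $h$ modulo $p$. Then $gb/m$ defines a Brauer class of period $m$ on $X'$.

For an invariant stable bundle, $\int\delta(E)x^{2n-2}$ is a constant multiple of $q(x)^{n-1}$, by the argument at the beginning of the proof of Lemma~\ref{l-congruence}. The same is true for $c_2(X)$. Hence the ratio of the two sides of the inequality is independent of the K\"ahler class, and it is preserved by the bijection of Theorem~\ref{t-transport}. All claims now follow from Theorem~\ref{t-polarized} applied to $X'$.
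\end{proof}

\end{document}
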